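\documentclass[letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\me}{\mathsf{e}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
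\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Stationary solutions of quasi-periodic Burgers flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the random force in the viscous Burgers equation is periodic in space, each mean velocity carries a unique stationary solution, and its potential is bounded up to a linear term. We ask whether this survives when the force contains two incommensurate spatial frequencies. For Gaussian kicks we prove that it does, for Lebesgue almost every frequency ratio, at every viscosity and every strength of the forcing: the stationary solution is real analytic, quasi-periodic and attracting. The conclusion fails for a residual set of ratios. For weak forcing it holds with any Diophantine vector of frequencies.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}

Fix $\nu,\beta>0$, a vector $\omega\in\R^n$ and a phase $\vp\in\bT^n=\R^n/\Z^n$. We study the randomly kicked Burgers equation
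\begin{equation}\label{e.burgers}
\partial_tu=\frac\nu2\partial_x^2u+\frac\nu2\partial_x(u^2)+\sum_{j\in\Z}\partial_x\big[F_j(\vp+\omega x)\big]\,\delta_{j-\frac12}(t),\qquad x\in\R .
\end{equation}
The kicks are independent and stationary Gaussian fields on $\bT^n$,
\[
F_j(\vp)=\beta\sum_{k\in\cK}b_k\big(\xi_{j,k}\cos2\pi k\cdot\vp+\xi'_{j,k}\sin2\pi k\cdot\vp\big),
\]
where $\cK\subset\Z^n\setminus\{0\}$ is finite, $b_k>0$, and the $\xi_{j,k},\xi'_{j,k}$ are independent standard Gaussians.

Let $s\le t$ be integers and $\theta\in\R$. If $u(s,x)=\theta+\partial_x[h(\vp+\omega x)]$ with $h\in C(\bT^n)$, then $u(t,\cdot)$ has the same form. We denote the new potential by $\Phi^\theta_{s,t}h$, normalized so that its exponential has integral $1$. It does not depend on the phase. With $D=\omega\cdot\nabla$, we say that \eqref{e.burgers} is \emph{flat} if, for every $\theta\in\R$, there is a stationary sequence $\{\sH_t\}_{t\in\Z}$ of random functions on $\bT^n$ with the following properties.
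\begin{enumerate}
\item[(i)] $\sH_t$ is a measurable function of $\{F_j\}_{j\le t}$. Almost surely, it is real analytic and $\Phi^\theta_{s,t}\sH_s=\sH_t$.
\item[(ii)] Almost surely, for every $h\in C(\bT^n)$, we have $\Phi^\theta_{s,t}h\to\sH_t$ and $D\Phi^\theta_{s,t}h\to D\sH_t$ uniformly as $s\to-\infty$. Moreover, for some $c,C>0$,
\[
\PP\big[\|\Phi^\theta_{s,t}0-\sH_t\|_{L^\infty}>e^{-(t-s)^c}\big]\le Ce^{-(t-s)^c}.
\]
\item[(iii)] If a random sequence $\{h_t\}_{t\in\Z}$ is tight in $C(\bT^n)$ and satisfies $\Phi^\theta_{s,t}h_s=h_t$, then $h_t=\sH_t$ almost surely.
\end{enumerate}
Thus flatness is the one-force-one-solution principle, uniformly on the whole line, together with the statement that the interface $x\mapsto\sH_t(\vp+\omega x)$ has finite width. For $n=1$ it goes back to Sinai \cite{Sin91}.

We call $\omega$ \emph{Diophantine} if there are $\gamma>0$ and an integer $\tau\ge1$ such that
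\begin{equation}\label{e.dio}
|k\cdot\omega|\ge\gamma|k|^{-\tau},\qquad k\in\Z^n\setminus\{0\}.
\end{equation}
Our main theorem treats two frequencies, with no smallness assumption.

\begin{theorem}\label{t.main}
Let $\omega=(1,\alpha)$ be Diophantine, and suppose that
\begin{equation}\label{e.khinchin}
\liminf_{q\to\infty}\,q\,(\log q)\dist(q\alpha,\Z)=0 .
\end{equation}
Then \eqref{e.burgers} is flat for all $\nu$, $\beta$, $\cK$ and $\{b_k\}$. In particular, this holds for Lebesgue almost every $\alpha$.
\end{theorem}

The last sentence follows from Khinchin's theorem \cite{Khi64}. When the forcing is weak, neither \eqref{e.khinchin} nor the restriction to two frequencies is needed.

\begin{theorem}\label{t.weak}
For every Diophantine $\omega\in\R^n$ and all $\nu,\cK,\{b_k\}$, there is $\beta_0>0$ such that \eqref{e.burgers} is flat for $\beta<\beta_0$.
\end{theorem}

\subsubsection*{Generic frequencies}
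One cannot replace ``almost every'' by ``every irrational'' in Theorem~\ref{t.main}, however small $\beta$ is.

\begin{theorem}\label{t.generic}
Let $\omega=(1,\alpha)$, and fix $\nu,\beta,\cK,\{b_k\}$ with $\cK$ spanning $\R^2$. For a residual set of $\alpha$, the oscillations of $\Phi^0_{0,t}0$, $t\ge0$, are not tight. For these $\alpha$, \eqref{e.burgers} is not flat.
\end{theorem}

\subsection{Context}

The ergodic theory of the randomly forced Burgers equation has mostly been developed in two settings. The first is that of periodic forcing; see \cite{Sin91,GIKP05} for positive viscosity and \cite{EKMS00} for the inviscid equation. At positive viscosity, the Hopf--Cole transformation gives a product of random positive kernels on a compact space, and such a product forgets its initial condition exponentially fast. The second is that of forcing on the line with decaying spatial correlations. There, global and stationary solutions were constructed in \cite{BCK14,Bak16,BL19,DGR21}. The potential is expected to be rough in that setting, with the fluctuations of the KPZ universality class.

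Quasi-periodic forcing falls between the two. The phase space $\bT^n$ is compact, but the viscosity acts only along the direction $\omega$, so there is no spectral gap. There is also no independence in space. Deterministic quasi-periodic forces were studied by Sinai \cite{Sin98}, and the related question of quasi-periodic ground states by Kozlov \cite{Koz83}. For random forcing, the closest results that we know are those of Espitia, Frid and Marroquin \cite{EFM22a,EFM22b}. They construct unique invariant measures in Besicovitch spaces for conservation laws with a Lipschitz flux, which excludes the Burgers nonlinearity. An invariant measure for $u$ also does not say whether the antiderivative of $u-\theta$ is bounded, and that is where the small divisors $k\cdot\omega$ enter. To our knowledge, the extension of Sinai's theorem to a random force with two incommensurate frequencies was open, even for small $\beta$.

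A scaling heuristic explains why two frequencies form a borderline case. A polymer of length $t$ moves a distance $\sqrt t$, and so explores $\bT^2$ at resolution $t^{-1/2}$. A transversal shift of that size changes its energy by an amount of order one. The effective disorder is therefore the same at all scales, and no small parameter appears by itself. We obtain one from a single large partial quotient of $\alpha$. The proof has two parts.
\begin{enumerate}
\item A multi-scale argument reduces flatness to two estimates on a finite time interval. It works for every Diophantine $\omega$.
\item At a large partial quotient, we verify these estimates for any $\beta$. We have no useful control on the solution at smaller scales. We therefore work with ratios of solutions, and control them by total positivity and shear invariance.
\end{enumerate}

The plan of reaching a perturbative regime at a good scale of the continued fraction is that of Herman's theorem on circle diffeomorphisms \cite{Her79} and of the work of Avila and Krikorian on cocycles \cite{AK06}. The treatment of rare bad intervals follows Fr\"ohlich and Spencer \cite{FS83}, and the weights in Fourier space are a variant of those of Combes and Thomas \cite{CT73}. The energy \eqref{e.energy} is a general relative entropy in the sense of \cite{MMP05}. The polymer representation goes back to \cite{Sin91,Kif97}, and shear invariance is a basic tool in \cite{BCK14,BL19}. Dunlap and Gu \cite{DG23} use both to analyze the linearized Burgers flow on the circle. We use the same description of the linearized flow as transport along the polymer.

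\begin{remark}
We do not settle the case of large $\beta$ when $n\ge3$, or when $\alpha$ violates \eqref{e.khinchin}, as the golden mean does. We also do not treat forcing that is white in time. The discreteness of the kicks is used in Lemma~\ref{l.force}(ii).
\end{remark}

\subsection{Organization of the paper}
Section~\ref{s.setup} introduces the transfer operators and the polymer. The finite-size criterion is proved in Section~\ref{s.criterion}. Sections~\ref{s.spread} and~\ref{s.analytic} contain the non-perturbative estimates for two frequencies. Theorems~\ref{t.main} and~\ref{t.weak} are proved in Section~\ref{s.proof}, and Theorem~\ref{t.generic} in Section~\ref{s.generic}. A Gaussian estimate is deferred to the appendix.

\subsection*{Notations and conventions}
\begin{enumerate}
\item $\PP$ and $\EE$ refer to the kicks, and $\E$ to an auxiliary Brownian motion or bridge with variance $\nu$ per unit time. Its transition density is $p_t$.
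\item Time intervals $I=[s,t]$ have integer endpoints, $|I|=t-s$, and $\sum_{j\in I}$ runs over $s<j\le t$. The \emph{reversal} of $I$ carries the same kicks in the opposite order.
\item We set $\me_k(\vp)=e^{2\pi ik\cdot\vp}$, and $A(k,k')$ is the $k$th Fourier coefficient of $A\me_{k'}$. For $0<r\le1$,
\[
\|f\|_r=\sum_ke^{r|k|}|\hat f(k)|,\qquad\|A\|_r=\sum_ke^{r|k|}\sup_{k'}|A(k'+k,k')| .
\]
Lebesgue norms are always written as $\|\cdot\|_{L^p}$. Note that $\|F_j\|_1$ has Gaussian tails.
\item For positive functions, $d(f,f')=\osc\log(f/f')$, where $\osc=\sup-\inf$. Positive operators do not increase $d$.
\item A \emph{leaf} is a line $x\mapsto\vp+\omega x$. We often identify a function on $\bT^n$ with its restriction to a leaf.
\item We write $x=y\pm\eps$ for $|x-y|\le\eps$. The constants $c,C>0$ may depend on the data of \eqref{e.burgers} and on parameters that have been fixed, but never on the large parameters $\ell$ and $q$.
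\end{enumerate}

\section{From Burgers to positive operators}\label{s.setup}

Let $H=e^{\nu D^2/4}$. For $I=[s,t]$, define
\[
A_j=He^{F_j}H,\qquad A_I=A_{s,t}=A_t\cdots A_{s+1},\qquad Z_I=A_I1,\qquad Z_I^*=A_I^*1 .
\]
By the Hopf--Cole transformation, $\Phi^0_{s,t}h=\log A_{s,t}e^h$ up to a constant. The adjoint $A_I^*$ is the operator of the reversal of $I$, so it has the same law as $A_I$.

For $\theta\ne0$, conjugation by $e^{\theta x}$ replaces $H$ by a multiple of $H$ composed with the translation by $\nu\theta\omega/2$. In a moving frame, this translates each kick by a deterministic vector, which preserves the law of the kicks. It also translates the initial potential. We will prove convergence uniformly over compact sets of initial potentials, so it is enough to consider $\theta=0$.

\subsection{The kernel on a leaf}
We have $A_If(\vp+\omega x)=\int K_I^\vp(x,y)f(\vp+\omega y)dy$, with
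\begin{equation}\label{e.kernel}
K_I^\vp(x,y)=p_{|I|}(x-y)\,\E\exp\sum_{j\in I}F_j\big(\vp+\omega B_{j-\frac12}\big),
\end{equation}
where $B$ is a bridge from $y$ at time $s$ to $x$ at time $t$. Once a leaf is fixed, we drop $\vp$ and let $A_I$ act by this kernel on functions on $\R$ of at most exponential growth. We need three properties.
\begin{enumerate}
\item[(a)] \emph{Covariance.} $K_I^\vp(x+z,y+z)=K_I^{\vp+\omega z}(x,y)$. The law of the kernel is also invariant under $(\vp,x,y)\mapsto(-\vp,-x,-y)$.
\item[(b)] \emph{Total positivity.} If $x'<x$, then $K_I(x,y)/K_I(x',y)$ is nondecreasing in $y$. This holds for the heat kernel, and is preserved by positive multipliers and by composition \cite{Kar68}.
\item[(c)] \emph{Shear invariance.} For $\theta\in\R$, \eqref{e.kernel} gives
\begin{equation}\label{e.shear}
e^{\theta(y-x)}K_I^\vp(x,y)=e^{\nu\theta^2|I|/2}\,\tilde K_I^\vp(x,y-\nu\theta|I|).
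\end{equation}
Here $\tilde K$ is built from the kicks $F_j(\cdot+\nu\theta(t-j+\frac12)\omega)$, so it has the same law as $K$.
\end{enumerate}

When $n=2$ we also need a bound on the dependence on $\vp_2$. Put
\[
W_I=\sup_{\vp\in\bT^2,\ x,y\in\R}\big|\partial_{\vp_2}\log K_I^\vp(x,y)\big| .
\]

\begin{lemma}\label{l.force}
There are $c,C>0$ such that, for every $I$ with $|I|\ge1$:
\begin{enumerate}
\item[(i)] $\EE\big|\partial_{\vp_2}\log\int K_I^\vp(0,y)e^{\theta y}dy\big|\le C|I|^{1/2}$ for all $\vp$ and $\theta$;
\item[(ii)] $\PP[W_I>\lambda|I|^{1/2}]\le C|I|^{12}e^{-c\lambda^2}$ for all $\lambda\ge1$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{s.gauss}.

\subsection{The polymer on the torus}
Fix $I=[s,t]$ and let $\lambda_I=\int Z_I=\int Z_I^*$. Run the diffusion $\vp_\sigma$ with generator $\frac\nu2D^2$ from the uniform law, and tilt its law by $\lambda_I^{-1}\exp\sum_{j\in I}F_j(\vp_{j-1/2})$. We write $\langle\cdot\rangle_I$ for the resulting expectation. At an integer time $\sigma\in I$, the density of $\vp_\sigma$ is
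\[
g_\sigma=\lambda_I^{-1}Z_{s,\sigma}Z^*_{\sigma,t}.
\]
For a complex function $f$, the ratio $v_\sigma=A_{s,\sigma}f/Z_{s,\sigma}$ solves the linearization of the flow of potentials. For $\sigma\le\sigma'$, the variable $v_{\sigma'}(\vp_{\sigma'})$ is the conditional expectation of $v_\sigma(\vp_\sigma)$ given $\vp_{\sigma'}$. Hence
\begin{equation}\label{e.energy}
\cE_\sigma:=\int g_\sigma|v_\sigma|^2\quad\text{satisfies}\quad\cE_\sigma-\cE_{\sigma'}=\big\langle|v_\sigma(\vp_\sigma)-v_{\sigma'}(\vp_{\sigma'})|^2\big\rangle_I\ge0 .
\end{equation}

\section{A finite-size criterion for flatness}\label{s.criterion}

In this section $n$ is arbitrary and $\omega$ satisfies \eqref{e.dio}. Define
\[
m_I=\min(\min Z_I,\min Z_I^*),\qquad X_r(I)=\log\frac{\|A_I\|_r}{m_I}.
\]
The operator norm $\|\cdot\|_r$ is submultiplicative, is invariant under adjoints, and dominates the operator norm on $L^2$. It also satisfies $\|\me_{-k}Af\|_r\le\|A\|_r\|\me_{-k}f\|_r$. Since $m_I$ is supermultiplicative, $X_r$ is subadditive under concatenation of intervals. Moreover,
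\begin{equation}\label{e.crude}
\max(\osc\log Z_I,\osc\log Z_I^*)\le X_r(I)\le2\sum_{j\in I}\|F_j\|_1 .
\end{equation}

Let $1\le t_0\le\ell$ be integers and $[\sigma,\sigma+t_0]\subset I$. We say that $\sigma$ is \emph{$\ell$-elliptic in $I$} if, for all continuous $v,v':\bT^n\to\mathbb C$ and all $y\in\R$,
\begin{multline}\label{e.elliptic}
\int g_\sigma(\vp)g_\sigma(\vp+\omega y)\,|v(\vp)-v(\vp+\omega y)|^2d\vp\\
\le\ell(1+y^2)\big\langle|v(\vp_\sigma)-v'(\vp_{\sigma+t_0})|^2\big\rangle_I .
\end{multline}
Set $P=12+16\tau$ and $T=\ell^P$. For $\ell^{-1}\le r\le1$, let $\mathbf H(\ell,r,p)$ denote the following two conditions, for some $t_0\le\ell$.
\begin{enumerate}
\item[(H1)] With probability at least $1-T^{-8P}$, we have $X_r(J)\le\ell$ for all $J\subset[0,T]$.
\item[(H2)] If $0\le\sigma-s\le T$ and $0\le t-\sigma-t_0\le T$, then $\sigma$ is $\ell$-elliptic in $[s,t]$ with probability at least $p$.
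\end{enumerate}
The aim of this section is the following criterion.

\begin{theorem}\label{t.criterion}
There is $\ell_*$, depending only on $n,\gamma,\tau,\cK,\{b_k\}$ and an upper bound on $\beta$, such that \eqref{e.burgers} is flat whenever $\mathbf H(\ell,r,\frac14)$ holds for some $\ell\ge\ell_*$ and some $r$.
\end{theorem}

We assume from now on that $\mathbf H(\ell,r,p)$ holds with $p\ge\frac15$ and $\ell$ large. Put
\[
N=\ell^2/r,\qquad N_1=\ell^3/r,\qquad\rho=\tfrac13\gamma N_1^{-\tau},\qquad\cR=\{k\in\Z^n:|k\cdot\omega|\le\rho\}.
\]
By \eqref{e.dio}, distinct points of the resonant set $\cR$ are more than $N_1$ apart.

An interval $J$ of length $\sqrt T$ is \emph{dissipative} if at least $\sqrt T/20$ times are $\ell$-elliptic in $J$. By (H2), the expected number of such times is at least $\sqrt T/6$, so $J$ is dissipative with probability at least $\frac1{10}$. An interval of length $T$ is \emph{good} if $X_r\le\ell$ on all its subintervals, and if both it and its reversal contain a dissipative interval. Otherwise it is \emph{bad}. By independence,
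\begin{equation}\label{e.bad}
\PP\big[[0,T]\text{ is bad}\big]\le\PP\Big[\max_{J\subset[0,T]}X_r(J)>\ell\Big]+2(0.9)^{\sqrt T}\le2T^{-8P}.
\end{equation}

\subsection{Decay away from the resonances}

\begin{lemma}\label{l.decay}
Let $J$ be dissipative, with $X_r\le\ell$ on all its subintervals, and let $\|\me_{-k}f\|_r\le1$.
\begin{enumerate}
\item[(i)] If $\dist(k,\cR)>N$, then $\|A_Jf\|_{L^2}\le e^{4\ell-\ell^2}m_J$.
\item[(ii)] If $k=0$ and $\int A_Jf=0$, then $\|A_Jf\|_{L^2}\le e^{4\ell-\ell^3}m_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $J=[s,t]$ and use the notation of \eqref{e.energy}. We have $g_\sigma v_\sigma=\lambda_J^{-1}Z^*_{\sigma,t}A_{s,\sigma}f$ and $\lambda_J\ge m_{s,\sigma}m_{\sigma,t}$, so
\[
\|g_\sigma\|_r\le e^{2\ell},\qquad\|\me_{-k}g_\sigma v_\sigma\|_r\le e^{2\ell}.
\]
In case (ii), $\int g_\sigma v_\sigma=\lambda_J^{-1}\int A_Jf=0$. Thus the projection of $g_\sigma v_\sigma$ onto the modes in $\cR$ has $L^2$ norm at most $\eps$, where $\eps=e^{2\ell-\ell^2}$ in case (i) and $\eps=e^{2\ell-\ell^3}$ in case (ii).

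Choose an even probability density $\chi$ on $\R$, with Fourier transform supported in $[-\rho,\rho]$ and $\int y^2\chi\le C\rho^{-2}$. Let $\chi*f=\int\chi(y)f(\cdot+\omega y)dy$. This operation keeps only modes in $\cR$, so $\chi*g_\sigma\ge1-e^{2\ell-\ell^3}\ge\frac12$. Integrating the left side of \eqref{e.elliptic} against $\chi$, with $v=v_\sigma$, gives
\[
2\int g_\sigma|v_\sigma|^2\,(\chi*g_\sigma)-2\re\int\overline{g_\sigma v_\sigma}\;\chi*(g_\sigma v_\sigma)\ge\cE_\sigma-2\eps^2 .
\]
By \eqref{e.energy}, at every elliptic time we therefore have
\[
\cE_\sigma-\cE_{\sigma+t_0}\ge c\ell^{-1}\rho^2(\cE_\sigma-2\eps^2).
\]
Here $\rho\ge c\ell^{-4\tau}$, and there are at least $\sqrt T/(20\ell)=\ell^{5+8\tau}/20$ non-overlapping intervals $[\sigma,\sigma+t_0]$ with $\sigma$ elliptic. Since $\cE$ is nonincreasing and $\cE_s\le1$, we get $\cE_t\le2\eps^2+e^{-c\ell^4}\le3\eps^2$. Finally,
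\[
\|A_Jf\|_{L^2}^2\le\lambda_J(\max Z_J)\,\cE_t\le e^{2\ell}m_J^2\,\cE_t .\qedhere
\]
\end{proof}

\begin{lemma}\label{l.good}
Let $I$ be good.
\begin{enumerate}
\item[(i)] If $\dist(k',\cR)>N$ or $|k-k'|>N$, then $|A_I(k,k')|\le e^{-\ell^2/2}m_I$.
\item[(ii)] If $f>0$ and $\|f\|_r\le e^\ell\min f$, then $d(A_If,Z_I)\le e^{-\ell^3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $I$ into consecutive intervals $J_1,J,J_2$, with $J$ dissipative. If $\dist(k',\cR)>N$, Lemma~\ref{l.decay}(i) applied to a multiple of $A_{J_1}\me_{k'}$ gives $\|A_I\me_{k'}\|_{L^2}\le e^{6\ell-\ell^2}m_I$. If $|k-k'|>N$, we use $X_r(I)\le\ell$. This proves (i).

For (ii), let $f_1$ be the multiple of $A_{J_1}f$ with minimum $1$, so that $\|f_1\|_r\le e^{2\ell}$. Choose $b\in[1,e^{2\ell}]$ so that $f_2=A_J(f_1-b)$ has integral zero. Then $\|f_2\|_r\le2e^{3\ell}m_J$, and Lemma~\ref{l.decay}(ii) gives $\|f_2\|_{L^2}\le2e^{6\ell-\ell^3}m_J$. Splitting the Fourier series at $|k|=N_1$, we obtain
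\[
\|f_2\|_{L^\infty}\le CN_1^{n/2}\|f_2\|_{L^2}+e^{-\ell^3}\|f_2\|_r\le e^{7\ell-\ell^3}m_J .
\]
Thus $d(A_JA_{J_1}f,Z_J)\le3e^{7\ell-\ell^3}$. The same bound holds for $f=1$. We conclude by the triangle inequality and an application of $A_{J_2}$.
\end{proof}

\subsection{Products over good intervals}
Let $I_0,I_1,\dots,I_M$ be consecutive intervals, in increasing order of time, with union $I$. Suppose that $I_1,\dots,I_M$ are good and that $X_r(I_0)\le\ell$; the interval $I_0$ may be trivial. By Lemma~\ref{l.good}(ii), deleting the earliest interval moves $Z_I$ by at most $e^{-\ell^3/2}$ in the distance $d$. Repeating this gives
\begin{equation}\label{e.forget}
d(Z_I,Z_{I_M})\le Me^{-\ell^3/2}.
\end{equation}
The mirror statement holds for $Z^*$. The next lemma shows that the analytic norm does not grow with $M$ either.

\begin{lemma}\label{l.run}
Let $I$ be the union of consecutive good intervals $I_1,\dots,I_M$ with $M\le T^{4P}$. Let $\eta=\ell^{-1/2}$ and $r'=(1-4\eta)r$. Then $X_{r'}(I)\le5\ell^2$.
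\end{lemma}

\begin{proof}
Define $\Psi:\R^n\to\R^n$ as follows. For each $k_0\in\cR$, it collapses the ball $B(k_0,2N)$ to $k_0$. It is the identity outside the disjoint balls $B(k_0,N_1/2)$, and it is radially affine on the remaining annuli. Then $\Psi$ is $(1+\eta)$-Lipschitz and $|\Psi(k)-k|\le2N$.

For $\zeta\in\R^n$ with $|\zeta|\le(1-3\eta)r$, let $A^\zeta$ be the matrix with entries $e^{\zeta\cdot(\Psi(k)-\Psi(k'))}A(k,k')$. This conjugation respects products. An entry of $A_{I_i}^\zeta-A_{I_i}$ vanishes unless Lemma~\ref{l.good}(i) applies to it. In that case we interpolate, with exponents $\eta$ and $1-\eta$, between that lemma and the bound $e^{\ell-r|k-k'|}m_{I_i}$. This bounds the entry by $e^{\ell-\ell^{3/2}/2-\eta r|k-k'|}m_{I_i}$, and so
\begin{equation}\label{e.conj}
\|A_{I_i}^\zeta-A_{I_i}\|_{L^2\to L^2}\le e^{-10\ell}m_{I_i}.
\end{equation}

For $0\le i\le M$, set $Z_{(i)}=Z_{I_1\cup\dots\cup I_i}$ and $Z^*_{(i)}=Z^*_{I_{i+1}\cup\dots\cup I_M}$. By \eqref{e.forget}, their logarithms have oscillation at most $\ell+1$. Consider the norms
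\[
|f|_i^2=\int|f|^2Z^*_{(i)}/Z_{(i)} .
\]
By \eqref{e.energy}, $A_{I_i}$ is a contraction from $|\cdot|_{i-1}$ to $|\cdot|_i$. We have $\min Z_{(i)}\ge m_{I_i}\min Z_{(i-1)}$ and $\min Z^*_{(i-1)}\ge m_{I_i}\min Z^*_{(i)}$. Hence \eqref{e.conj} shows that $A^\zeta_{I_i}$ has norm at most $1+e^{-8\ell}$ between the same spaces. Multiplying these bounds,
\[
\|A_I^\zeta\|_{L^2\to L^2}\le2(\max Z_I\,\max Z_I^*)^{1/2}\le2e^{2\ell+2}m_I .
\]
Taking $\zeta$ parallel to $k-k'$ gives
\[
|A_I(k,k')|\le2e^{2\ell+2+4rN}e^{-(1-3\eta)r|k-k'|}m_I .
\]
Since $rN=\ell^2$, the lemma follows by summation.
\end{proof}

\subsection{Proof of Theorem~\ref{t.criterion}}
Let $\ell'=T^4$ and $T'=(\ell')^P=T^{4P}$. We first show that $\mathbf H(\ell,r,p)$ implies $\mathbf H(\ell',r',p-T^{-1})$, with the same $t_0$.

Divide $[0,T']$ into intervals of length $T$. By \eqref{e.bad} and independence, the probability that $T$ or more of them are bad is at most $(2T'T^{-8P})^T\le e^{-T}$. Outside another event of probability $e^{-T}$, all kicks in $[0,T']$ satisfy $\|F_j\|_1\le T$. Any $J\subset[0,T']$ then consists of fewer than $T$ bad intervals, at most two incomplete intervals, and at most $T$ strings of good intervals. By \eqref{e.crude} and Lemma~\ref{l.run},
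\[
X_{r'}(J)\le(T+2)(2T^2+5\ell^2)\le\ell'.
\]
This proves (H1) at the new scale, with failure probability at most $2e^{-T}$.

For (H2), suppose that $\sigma-s$ and $t-\sigma-t_0$ are at most $T'$. Replace $s$ by $\max(s,\sigma-T)$ and $t$ by $\min(t,\sigma+t_0+T)$. By \eqref{e.bad} and \eqref{e.forget}, with probability at least $1-T^{-1}$ this moves $Z_{s,\sigma}$ and $Z^*_{\sigma+t_0,t}$ by at most $1$ in the distance $d$. The law of $(\vp_\sigma,\vp_{\sigma+t_0})$ then changes by a density in $[e^{-2},e^2]$. So the constant in \eqref{e.elliptic} changes by a factor of at most $e^6\le\ell'/\ell$, which proves (H2).

Iterating, we obtain parameters $\ell_j,T_j,r_j,p_j$ with $p_j\ge\frac15$ and $r_j\downarrow r_\infty>0$. Let $\mathcal B_j$ be the event that some interval of length $T_j$ in $[-T_{j+1},0]$ is bad at the $j$th scale. The first inequality in \eqref{e.bad}, together with the improved bound for (H1), gives $\PP[\mathcal B_j]\le C\exp(-T_{j+1}^c)$. Outside $\mathcal B_j$, \eqref{e.forget} yields
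\begin{equation}\label{e.cauchy}
d(Z_{s,0},Z_{-T_j,0})\le T_{j+1}e^{-\ell_j^3/2},\qquad-T_{j+1}\le s\le-T_j .
\end{equation}
By the Borel--Cantelli lemma, $\Phi^0_{s,0}0$ converges uniformly to a limit $\sH_0$, at the rate required in (ii). We define $\sH_t$ by shifting time. This sequence is stationary and adapted, and $\Phi^0_{s,t}\sH_s=\sH_t$ by continuity.

To prove analyticity, let $f_j=Z_{-T_j,0}/\int Z_{-T_j,0}$. Outside $\mathcal B_j$, the $k$th Fourier coefficient of $f_{j+1}-f_j$ is at most $e^{-\ell_j^3/3}$ by \eqref{e.cauchy}. It is also at most $2e^{5\ell_j^2-r_\infty|k|}$ by Lemma~\ref{l.run}. The geometric mean of these bounds shows that $f_j$ converges in $\|\cdot\|_{r_\infty/4}$. Hence $e^{\sH_0}$, and therefore $\sH_0$, is real analytic.

Let $f$ be a positive trigonometric polynomial. For large $j$, Lemma~\ref{l.good}(ii) applies to $f$ on $[s,s+T_j]$, for all $s$ as in \eqref{e.cauchy}. Thus $d(A_{s,0}f,Z_{s,0})\to0$. Since $A_{s,0}$ does not increase $d$, it follows by approximation that $\Phi^0_{s,0}h\to\sH_0$ uniformly over $h$ in compact subsets of $C(\bT^n)$. This also implies (iii). The convergence of the derivatives follows because $DH$ is bounded on $C(\bT^n)$. \qed

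\section{Spreading of the polymer at a large partial quotient}\label{s.spread}

In this section and the next, $\omega=(1,\alpha)$ is as in Theorem~\ref{t.main}. Let $p/q$ be a convergent of $\alpha$, let $q'$ be the next denominator, and set
\[
\delta=q\alpha-p,\qquad a=\Big\lfloor\frac1{q|\delta|}\Big\rfloor,\qquad\bn=(0,1).
\]
Recall from \cite{Khi64} that $(q+q')^{-1}<|\delta|<1/q'$, that $\dist(q'\alpha,\Z)<|\delta|$, and that $\dist(m\alpha,\Z)\ge|\delta|$ for $0<m<q'$. By \eqref{e.khinchin}, there is a sequence of convergents along which
\begin{equation}\label{e.alarge}
a/\log q\to\infty .
\end{equation}
All statements below are for sufficiently large $q$ in this sequence. In particular $aq/2\le q'\le2aq$, and every fixed power of $aq$ is $e^{o(a)}$.

An interval $I$ is \emph{$\eps$-regular} if $|\delta|W_J\le\eps$ for all $J\subset I$. By Lemma~\ref{l.force}(ii), a union bound and \eqref{e.alarge}, for fixed $\eps$ and $L$ we have
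\begin{equation}\label{e.regular}
\PP[I\text{ is not $\eps$-regular}]\le e^{-ca}\qquad\text{if }|I|\le Laq^2 .
\end{equation}
Since $q\omega=\delta\bn$ in $\bT^2$, on an $\eps$-regular interval we have
\begin{equation}\label{e.periodic}
K_I(x+q,y+q)=e^{\pm\eps}K_I(x,y).
\end{equation}

We say that a positive continuous function $G$ on $\R$ has \emph{slope at most $\kappa$} if $G(y+q)=e^{\pm\kappa}G(y)$ for all $y$. For a function on $\bT^2$, we require this on every leaf. By \eqref{e.periodic}, applying $A_I$ increases the slope by at most $\eps$.

The main object of this section is
\[
\Gamma_I(x,y)=\log K_I(x,y)-\log K_I(x-q,y).
\]
It is nondecreasing in $y$ by total positivity. By \eqref{e.kernel}, it differs from an affine function of $y$ with derivative $q/(\nu|I|)$ by at most $2\sum_{j\in I}\|F_j\|_1$. On an $\eps$-regular interval,
\begin{equation}\label{e.step}
\log K_I(x,y+q)-\log K_I(x,y)=-\Gamma_I(x,y)\pm\eps .
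\end{equation}
We define the \emph{width}
\[
w_I^\kappa(x)=q^{-1}\big|\{y:|\Gamma_I(x,y)|\le\kappa\}\big| .
\]
By covariance, it is the restriction to the leaf of a function on $\bT^2$. Suprema and infima below are taken over $\bT^2$.

\begin{proposition}\label{p.width}
Let $0<\kappa\le1$ and $w>0$.
\begin{enumerate}
\item[(i)] There is an integer $M$ such that $\PP[\inf w_I^\kappa\ge w]\ge\frac13$ when $|I|=Mq^2$.
\item[(ii)] There is an integer $L$ such that $\PP[\inf w_I^\kappa\ge wa]\ge1-e^{-ca}$ when $|I|=Laq^2$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{p.width}}
We compare solutions with three mean velocities, driven by the same kicks. Let
\[
v_I^\pm(x)=\frac1{Z_I(x)}\int K_I(x,y)e^{\pm\kappa y/q}dy,\qquad\Lambda_I^\kappa=\log(v_I^+v_I^-),
\]
where here the signs $\pm$ correspond. The function $\Lambda_I^\kappa$ is defined on $\bT^2$, and it is nonnegative by the Cauchy--Schwarz inequality. By total positivity, $v_I^+$ is nondecreasing and $v_I^-$ is nonincreasing. By \eqref{e.shear}, at each point of the torus,
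\begin{equation}\label{e.mean}
\EE\Lambda_I^\kappa=\nu\kappa^2|I|/q^2 .
\end{equation}

\begin{lemma}\label{l.gain}
Let $0<\kappa\le1$. Let $I$ be $\frac\kappa{16}$-regular and consist of a possibly trivial interval $J'$ followed by an interval $J$. Then, for every $x$,
\[
\inf\Lambda_{J'}^\kappa+\Big(\frac\kappa8w_J^{\kappa/8}(x)-2\Big)_+\le\Lambda_I^\kappa(x)\le\sup\Lambda_{J'}^\kappa+2\kappa\,w_J^{4\kappa}(x)+9 .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the probability density proportional to $K_J(x,\cdot)Z_{J'}$, and let $v=v_{J'}^+$. Then $\Lambda_I^\kappa(x)=\log[\mu(v_{J'}^+)\mu(v_{J'}^-)]$. Therefore
\[
\inf\Lambda_{J'}^\kappa+\mathcal G\le\Lambda_I^\kappa(x)\le\sup\Lambda_{J'}^\kappa+\mathcal G,\qquad\mathcal G:=\log[\mu(v)\mu(1/v)]\ge0 .
\]
By \eqref{e.periodic} and \eqref{e.step},
\[
e^{\kappa/2}\le\frac{v(y+q)}{v(y)}\le e^{2\kappa},\qquad\log\frac{\mu(y+q)}{\mu(y)}=-\Gamma_J(x,y)\pm\frac\kappa8 .
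\]

For the upper bound, let $q\Delta(y)$ be the distance from $y$ to the interval $\{|\Gamma_J(x,\cdot)|\le4\kappa\}$. Then $\mu(\Delta>j)\le e^{-3\kappa j}$ for integers $j\ge0$, so $\mu(e^{2\kappa\Delta})\le3e^2$. Since $v$ is monotone,
\[
v(y)/v(y')\le\exp\big(2\kappa[w_J^{4\kappa}(x)+1+\Delta(y)+\Delta(y')]\big).
\]
Integrating against $\mu\otimes\mu$ gives $\mathcal G\le2\kappa w_J^{4\kappa}(x)+9$.

For the lower bound, cut $\R$ at the midpoint of $\{|\Gamma_J(x,\cdot)|\le\kappa/8\}$, and let $j=\lfloor w_J^{\kappa/8}(x)/2\rfloor$. Suppose that the left half-line $E$ has $\mu(E)\ge\frac12$. For $y\in E$ we have $(v\mu)(y+jq)\ge e^{\kappa j/4}(v\mu)(y)$. Hence
\[
\mu(v)\mu(1/v)\ge e^{\kappa j/4}\mu(v1_E)\mu(v^{-1}1_E)\ge\tfrac14e^{\kappa j/4}.
\]
If instead the right half-line has mass at least $\frac12$, we shift it to the left and exchange $v$ with $1/v$. In both cases $\mathcal G\ge\frac\kappa8w_J^{\kappa/8}(x)-2$.
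\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.width}]
Put $\kappa_1=\kappa/4$ and $\kappa_2=\kappa/128$, so that $4\kappa_2=\kappa_1/8$.

(i) Let $I=[-Mq^2,0]$ and $b=\nu\kappa_2^2M/10$, with $M$ so large that $b\ge7$. Write $\bar w_J=\sup w_J^{4\kappa_2}$. We claim that
\begin{equation}\label{e.stop}
\PP\big[\bar w_{[s,0]}>b\text{ for some }-Mq^2\le s<0\big]\ge\tfrac12 .
\end{equation}
We use a stopping argument in the manner of \cite{HJ74}. Let $s_0=0$, and let $s_{i+1}$ be the largest $s<s_i$ with $\bar w_{[s,s_i]}>b$. Let $\mathcal N$ be the number of $i\ge1$ with $s_i\in I$. These are stopping times for the kicks read backward. If \eqref{e.stop} fails, then $\PP[\mathcal N\ge i]\le2^{-i}$, and so $\EE\mathcal N\le1$.

Consider the event that $I$ is $\frac{\kappa_2}{16}$-regular and all its kicks satisfy $\|F_j\|_1\le q$. On this event every unit interval in $I$ has $\bar w\le1$. Cutting at the times $s_i$ and $s_i+1$ then divides $I$ into at most $2\mathcal N+1$ intervals with $\bar w\le b$. Lemma~\ref{l.gain} gives $\Lambda_I^{\kappa_2}\le(2\mathcal N+1)(2b+9)$. The complementary event has probability smaller than any power of $q^{-1}$, and always $\Lambda_I^{\kappa_2}\le\nu M+4\sum_{j\in I}\|F_j\|_1$. Taking expectations and using \eqref{e.mean}, we get $10b\le3(2b+9)+o(1)$. This is false, so \eqref{e.stop} holds.

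By \eqref{e.stop} and the lower bound in Lemma~\ref{l.gain}, with probability at least $\frac12-o(1)$,
\[
\sup\Lambda_I^{\kappa_1}\ge\kappa_1b/8-2 .
\]
We now pass to the infimum. The points $j\alpha$, $0\le j<q$, are $2/q$-dense modulo $1$. So every point of $\bT^2$ has the form $\psi\bn+\omega x$ with $|\psi|\le2/q$ and $0\le x\le q$. The functions $\log v_I^\pm$ are monotone, so by \eqref{e.periodic} each varies by at most $1$ on $[0,q]$ when $I$ is regular. Thus
\[
\osc\Lambda_I^{\kappa_1}\le4+\int_{-2/q}^{2/q}\big|\partial_\psi\Lambda_I^{\kappa_1}(\psi\bn)\big|\,d\psi .
\]
By Lemma~\ref{l.force}(i), the integral has expectation at most $C\sqrt M$, with $C$ independent of $M$. On the other hand, $b$ is proportional to $M$. For large $M$, Markov's inequality therefore gives $\inf\Lambda_I^{\kappa_1}\ge\kappa_1b/16$, together with regularity, with probability at least $\frac13$. Lemma~\ref{l.gain} with $J'$ trivial gives
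\begin{equation}\label{e.back}
\Lambda_I^{\kappa_1}\le2\kappa_1w_I^\kappa+9,
\end{equation}
and (i) follows by increasing $M$.

(ii) Apply (i) with $\kappa_1/8$ and $24/\kappa_1$ in place of $\kappa$ and $w$, and let $L$ be a multiple of the resulting $M$. Divide $I$ into intervals of length $Mq^2$. With probability at least $1-e^{-ca}$, the interval $I$ is $\frac{\kappa_1}{16}$-regular and the event in (i) occurs on at least $La/(4M)$ of them. By the lower bound in Lemma~\ref{l.gain}, each of these increases $\inf\Lambda^{\kappa_1}$ by at least $1$, and the others do not decrease it. We conclude by \eqref{e.back}, taking $L$ large.
\end{proof}

\subsection{Two consequences}
Let $Sf=f(\cdot+q)$. A large width makes the polymer endpoint insensitive to $S$.

\begin{lemma}\label{l.shift}
Let $0<\kappa\le1$. Suppose that $J$ is $\frac\kappa2$-regular, that $\inf w_J^\kappa\ge1/\kappa$, and that $G$ has slope at most $\frac\kappa2$. Let $\mu_x$ be the probability density proportional to $K_J(x,\cdot)G$. Then, with an absolute constant $C$:
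\begin{enumerate}
\item[(i)] $|A_J(1-S)f|\le C\kappa\,A_JG$ whenever $|f|\le G$;
\item[(ii)] $\|\mu_x-\mu_{x'}\|_{L^1}\le C\kappa$ whenever $|x-x'|\le q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[y_-,y_+]=\{|\Gamma_J(x,\cdot)|\le\kappa\}$. By \eqref{e.step}, the ratio $S\mu_x/\mu_x$ is at least $1$ to the left of this interval, at most $1$ to the right of it, and $e^{\pm2\kappa}$ on it. Telescoping on the right, we get
\[
\int(\mu_x-S\mu_x)_+\le2\kappa+\mu_x([y_+,y_++q]).
\]
For $0\le j\le1/\kappa$, the translate of $[y_+,y_++q]$ by $-jq$ has at least $e^{-2}$ times its mass. So this mass is at most $e^2\kappa$, and $\|\mu_x-S\mu_x\|_{L^1}\le20\kappa$. Part (i) follows, since
\[
|A_J(1-S)f(x)|\le\int|K_J(x,y+q)-K_J(x,y)|\,G(y+q)\,dy .
\]

By \eqref{e.periodic}, $\mu_{x-q}=e^{\pm2\kappa}S\mu_x$, which gives (ii) for $x'=x-q$. By total positivity, any two densities in the family $\{\mu_x\}$ cross once, and their distribution functions are ordered in $x$. Their $L^1$ distance is thus twice the largest gap between the distribution functions. For $x-q\le x'\le x$, this gap is largest at $x'=x-q$.
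\end{proof}

The second consequence is a bound on the slope that needs very little from the initial data.

\begin{lemma}\label{l.slope}
For $0<\kappa\le1$ there is an integer $L=L(\kappa)$ with the following property. If $|I|=Laq^2$, then with probability at least $1-e^{-ca}$, the function $A_If$ has slope at most $\kappa$ for every positive $f\in C(\bT^2)$ such that
\begin{equation}\label{e.rough}
f(\vp+z\delta\bn)\le e^af(\vp),\qquad\vp\in\bT^2,\quad z\in[-\sqrt a,\sqrt a].
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=\lceil40/\kappa\rceil q'$. Then $20a/\kappa\le Q/q\le Ca$, and $Q\omega=z\delta\bn$ in $\bT^2$ with $|z|\le C$. By \eqref{e.shear}, a shear subtracts a constant from $\Gamma_I$ and translates $y$. So by Proposition~\ref{p.width}(ii) and \eqref{e.regular}, we may assume that $I$ is $\frac\kappa{16}$-regular and that, on every leaf and for every $x$, the interval
\[
[y_1,y_2]=\{y:\kappa/4\le\Gamma_I(x,y)\le\kappa/2\}
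\]
has length at least $2Q$. Regularity also gives $K_I(x+Q,y+Q)=e^{\pm C}K_I(x,y)$.

The function $\Gamma'(y)=\log K_I(x,y)-\log K_I(x-Q,y)$ is nondecreasing. Let $\mu_0$ be the probability density proportional to $K_I(x,y)e^{\kappa y/(8q)}$. The change of variables $y\mapsto y+Q$ gives
\[
\mu_0(e^{-\Gamma'})\le e^{-\kappa Q/(8q)+C}\le e^{-5a/2+C}.
\]
By \eqref{e.step}, $S\mu_0\le e^{-\kappa/16}\mu_0$ on $[y_1,\infty)$, so $\mu_0$ gives mass at least $\frac12$ to $(-\infty,y_1+Q]$. It follows that $\Gamma'(y_1+Q)\ge5a/2-C$.

Now let $\mu$ be the probability density proportional to $K_I(x,\cdot)f$. For $y\ge y_1+Q$, \eqref{e.rough} yields
\[
\mu(y+Q)\le e^{-\Gamma'(y)+a+C}\mu(y)\le e^{-a}\mu(y).
\]
Hence $\mu((y_2,\infty))\le e^{-a}$, and
\[
\frac{A_If(x-q)}{A_If(x)}=\mu\big(e^{-\Gamma_I(x,\cdot)}\big)\ge e^{-\kappa/2}(1-e^{-a})\ge e^{-\kappa}.
\]
By reflection, the same bound holds with $x+q$ in place of $x-q$, on an event of the same probability.
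\end{proof}

\section{Analyticity over exponentially long times}\label{s.analytic}

We now bound the kernel at complex phases. Fix a leaf. For $z\in\mathbb C$, let $A_I(z)$ be the operator on functions on $\R$ with kernel $K_I(z)=K_I^{\vp+z\delta\bn}$. It is entire in $z$, and covariance gives
\begin{equation}\label{e.cov}
A_I(z+1)=SA_I(z)S^{-1}.
\end{equation}
So $A_I(z)$ is conjugate to $A_I$ at integer $z$. We will extend this approximately to complex $z$.

Fix $\vt_0=10^{-4}$ and a small absolute constant $\kappa_*$, to be chosen below. We call an interval $I$ of length $aq^2$ \emph{$\eps$-damping} if
\begin{itemize}
\item $I$ is $\eps$-regular and $\sum_{j\in I}\|F_j\|_1\le C_0|I|$;
\item $I$ contains at least $c_0a$ non-overlapping intervals $J$ with $\inf w_J^{\kappa_*}\ge1/\kappa_*$.
\end{itemize}
By \eqref{e.regular}, Proposition~\ref{p.width}(i) and Chernoff's bound, we can fix $C_0,c_0>0$, independently of $\eps$, so that $I$ is $\eps$-damping with probability at least $1-e^{-ca}$.

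For real $\psi$ with $|\psi|\le1$, we have $\re F_j(\vp+i\psi\bn)\le F_j(\vp)+C\psi^2\|F_j\|_1$. So for a subinterval $J$ of an $\eps$-damping interval, and for $|\im z|\le a$,
\begin{equation}\label{e.complex}
|K_J(z)|\le e^{C_1(\im z)^2/a}K_J(\re z)\le e^{C_1(\im z)^2/a+\eps|\re z|}K_J(0),
\end{equation}
where $C_1$ does not depend on $\eps$. Multiplying these bounds over many intervals would be useless. The main estimate of this section says that they do not accumulate.

\begin{proposition}\label{p.analytic}
There are $\eps\in(0,\kappa_*/2)$ and $\eta_1\in(0,1)$ such that the following holds with $R=\eta_1a$. Let $I_1,\dots,I_m$ be consecutive $\eps$-damping intervals, with $m\le e^{R/10}$. Suppose that $G_0,\dots,G_m$ have slope at most $\eps$ and that $G_i=A_{I_i}G_{i-1}$. Then
\[
|A_{I_m}(z)\cdots A_{I_1}(z)f|\le e^{R/200}G_m\qquad\text{for }|f|\le G_0,\ |z|\le R/4 .
\]
\end{proposition}

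\subsection{Damping of oscillations}
We use regularized fractional powers of $S$:
\[
U_z=\sum_{j\in\Z}e^{-(j-z)^2/a}\Big(\frac1{2\pi}\int_{-\vt_0}^{\vt_0}e^{-i(j-z)\vt}d\vt\Big)S^j,\qquad z\in\mathbb C .
\]
They commute with $S$, and $U_j=S^jU_0$ for $j\in\Z$.

\begin{lemma}\label{l.damp}
There is $c_1>0$ such that the following holds for all sufficiently small $\eps$. If $I$ is $\eps$-damping, $G$ has slope at most $\eps$, and $|f|\le G$, then on every leaf
\[
|A_I(1-U_0)f|\le e^{-c_1a}A_IG .
\]
\end{lemma}

\begin{proof}
Let $I=[0,t]$. For $\vt_0\le|\vt|\le\pi$ and $0\le\sigma\le t$, set
\[
f_\sigma(z)=A_{0,\sigma}(z)\sum_je^{-ij\vt-(j-z)^2/a}S^jf .
\]
Then $A_I(1-U_0)f$ is the integral of $f_t(0)/2\pi$ over these $\vt$, so it suffices to bound $f_t(0)$. By \eqref{e.cov},
\begin{equation}\label{e.twist}
f_\sigma(z+1)=e^{-i\vt}Sf_\sigma(z).
\end{equation}
Let $\eta>0$ be small, $\eps\le\eta$ and $R_0=\eta a$. In this proof, constants do not depend on $\eta$ or $\eps$.

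\emph{Step 1: a smooth weight.} For real $z$, define $G_0(z)$ by interpolating $\log S^jG$ linearly between the integers $z=j$. Put
\[
G_\sigma(z)=A_{0,\sigma}(z)G_0(z),\qquad\log\tilde G_\sigma(z)=\frac1{2R_0}\int_{-R_0}^{R_0}\log G_\sigma(z+\zeta)\,d\zeta .
\]
By regularity, $\log G_\sigma$ is $2\eps$-Lipschitz in $z$. Therefore
\begin{equation}\label{e.weight}
|\partial_z\log\tilde G_\sigma|\le2\eps,\qquad|\partial_z^2\log\tilde G_\sigma|\le2\eps/R_0,\qquad|\log(\tilde G_\sigma/G_\sigma)|\le2\eta^2a .
\end{equation}
Also $\tilde G_\sigma(z+1)=S\tilde G_\sigma(z)$, so $\tilde G_\sigma(z)$ has slope at most $2\eps$.

The kick $F_j$ exceeds the average of $F_j(\cdot+\zeta\delta\bn)$ over $|\zeta|\le R_0$ by at most $CR_0^2\delta^2\|F_j\|_1$. We insert this in the Feynman--Kac formula and apply H\"older's inequality to the average over $\zeta$. For $J=[\sigma,\sigma']$, this gives
\begin{equation}\label{e.super}
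A_J(z)\tilde G_\sigma(z)\le\exp\Big(CR_0^2\delta^2\sum_{j\in J}\|F_j\|_1\Big)\tilde G_{\sigma'}(z).
\end{equation}
Over a partition of $I$, these factors multiply to at most $e^{C\eta^2a}$.

Finally, $|S^jf|\le e^{\eps|j-\re z|}G_0(\re z)$. Summing the Gaussian series and using \eqref{e.complex} and \eqref{e.weight}, we obtain
\begin{equation}\label{e.strip}
|f_\sigma(z)|\le e^{C\eta^2a}\tilde G_\sigma(\re z),\qquad|\im z|\le R_0 .
\end{equation}

\emph{Step 2: an approximate eigenfunction of $S$.} Let $M_\sigma$ be the supremum of $|f_\sigma(z)|/\tilde G_\sigma(z)$ over real $z$ and over the spatial variable. Suppose that
\begin{equation}\label{e.threshold}
M_\sigma\ge e^{-\eta^{3/2}a}.
\end{equation}
Fix a real $z_0$ and a point in space, and let $b=\partial_z\log\tilde G_\sigma(z_0)$ at that point. Consider the entire function
\[
\Psi(z)=\frac{f_\sigma(z_0+z)}{M_\sigma\tilde G_\sigma(z_0)}\,e^{-bz-\eps z^2/R_0}.
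\]
By \eqref{e.weight}, $|\Psi|\le1$ on $\R$. By \eqref{e.weight} and \eqref{e.strip}, $|\Psi|\le e^{2\eta^{3/2}a}$ on the strip $|\im z|\le R_0$, provided $\eta$ is small. The three lines theorem gives $|\Psi(z)|\le e^{2\sqrt\eta|\im z|}$ on this strip. Cauchy's estimate on discs of radius $\eta^{-1/2}$ then gives $|\Psi'|\le e^2\sqrt\eta$ on $\R$. Comparing $\Psi(1)$ with $\Psi(0)$ and using \eqref{e.twist}, we get
\[
|(S-e^{i\vt})f_\sigma(z_0)|\le C\sqrt\eta\,M_\sigma\tilde G_\sigma(z_0).
\]

\emph{Step 3: contraction.} Let $J=[\sigma,\sigma']$ be one of the intervals of large width in $I$, and suppose that \eqref{e.threshold} holds. Write $1-e^{i\vt}=(1-S)+(S-e^{i\vt})$. By Lemma~\ref{l.shift}(i) and Step 2, for real $z$,
\[
|1-e^{i\vt}|\,|f_{\sigma'}(z)|\le C(\kappa_*+\sqrt\eta)\,M_\sigma A_J(z)\tilde G_\sigma(z),
\]
with an absolute constant $C$. We choose $\kappa_*$, and then $\eta$, so that $C(\kappa_*+\sqrt\eta)\le\frac12|1-e^{i\vt_0}|$.

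Up to the factors in \eqref{e.super}, $M_\sigma$ is nonincreasing in $\sigma$. It is halved across each of these $c_0a$ intervals unless \eqref{e.threshold} has failed. Since $M_0\le e^{C\eta^2a}$, we conclude that
\[
M_t\le e^{C\eta^2a}\max\big(2^{-c_0a},e^{-\eta^{3/2}a}\big).
\]
As $G_t(0)=A_IG$, the lemma follows from \eqref{e.weight}, with $c_1=\eta^{3/2}/2$ and $\eta$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{p.analytic}}
Let $\eta_1=\min(c_1/2,\vt_0/(1+C_1))$, and take $\eps\le\eta_1$ small enough for Lemma~\ref{l.damp}. We use the norm $\sup|f|/G_i$ at the end of $I_i$, and write $\|\cdot\|$ for the corresponding operator norms. Abbreviate $B_i(z)=A_{I_i}(z)$. Then $\|B_i(0)\|\le1$ and $\|S^j\|\le e^{\eps|j|}$. For $|z|\le R$,
\[
\|U_z\|\le C\sqrt a\,\exp(\vt_0R+R^2/a+\eps R+\eps^2a).
\]
Together with \eqref{e.complex}, this gives
\[
\|U_z\|,\ \|B_i(z)\|\le N_0:=e^{5\vt_0R}=e^{R/2000},\qquad|z|\le R .
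\]

We claim that the following three operators have norm at most $e^{-R/4}$ for $|z|\le R/4$:
\begin{equation}\label{e.three}
U_{-z}B_i(z)U_z-U_0B_i(0)U_0,\qquad U_zU_{-z}-U_0^2,\qquad B_i(z)(1-U_0).
\end{equation}
Applying them to a function and evaluating at a point reduces the claim to scalar analytic functions.

The first two vanish at all integers, by \eqref{e.cov}, and have norm at most $2N_0^3$ on $|z|\le R$. We divide by the Blaschke factors of this disc at the integers in $[-R/4,R/4]$. Each factor has modulus at most $8/15$ on $|z|\le R/4$. This gives the bound $2N_0^3(8/15)^{R/2-1}\le e^{-R/4}$.

For the third, we apply Lemma~\ref{l.damp} on the leaf through $\vp+z\delta\bn$, for $z\in[-R,R]$. It shows that the norm is at most $e^{-c_1a+\eps R}\le e^{-R}$ on this segment. On the whole disc the norm is at most $2N_0^2$. In each half-disc, the diameter has harmonic measure at least $\frac12$ from any point with $|z|\le R/4$. The two constants theorem gives the bound $2N_0e^{-R/2}\le e^{-R/4}$, and the claim is proved.

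Fix $|z|\le R/4$. From the last two operators in \eqref{e.three} we deduce that
\begin{equation}\label{e.insert}
\|B_i(z)-B_i(z)U_zU_{-z}\|\le e^{-R/5}.
\end{equation}
Call a sequence of $m$ operators \emph{$N$-bounded} if every product of consecutive terms has norm at most $N$. Suppose that $1\le N\le e^{R/20}$ and that each term is changed by at most $e^{-R/5}$. Expanding the products shows that the new sequence is bounded by $N(1+Ne^{-R/5})^m\le2N$.

We apply this three times. The sequence $B_i(0)$ is $1$-bounded, so $B_i(0)U_0^2$ is $2$-bounded by \eqref{e.insert}. After regrouping the factors, $U_0B_i(0)U_0$ is $2N_0^2$-bounded. By \eqref{e.three}, $U_{-z}B_i(z)U_z$ is $4N_0^2$-bounded. Regrouping again, $B_i(z)U_zU_{-z}$ is $4N_0^5$-bounded. By \eqref{e.insert}, $B_i(z)$ is $8N_0^5$-bounded, and $8N_0^5\le e^{R/200}$. \qed

\section{Proof of Theorems~\ref{t.main} and \ref{t.weak}}\label{s.proof}

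In both cases we check the hypothesis of Theorem~\ref{t.criterion}. We begin with Theorem~\ref{t.main}. Take $\eps$ and $R$ from Proposition~\ref{p.analytic}, and $L=L(\eps)$ from Lemma~\ref{l.slope}. Set
\[
\ell=\lfloor e^{c_2a}\rfloor,\qquad T=\ell^P,\qquad r=q^{-2}.
\]
Let $\Omega_q$ be the event that the following hold for $[0,3T]$ and for its reversal:
\begin{itemize}
\item every subinterval of length $aq^2$ is $\eps$-damping;
\item every subinterval of length $Laq^2$ is $\eps$-regular and satisfies the conclusion of Lemma~\ref{l.slope} with $\kappa=\eps$;
\item every kick has $\|F_j\|_1\le a$.
\end{itemize}
A union bound gives $\PP[\Omega_q^c]\le CTe^{-ca}$. We fix $c_2>0$ so small that this is at most $T^{-8P}$ and that $3T\le e^{R/10}$. By \eqref{e.alarge}, $\ell$ exceeds every fixed power of $aq$.

\subsection{The analytic bound}
We claim that on $\Omega_q$, for every $J\subset[0,3T]$, the function $Z_J$ has slope at most $\eps$, and
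\begin{equation}\label{e.long}
\int\big|K_J^{\vp+z\delta\bn}(0,y)\big|\,dy\le e^{R/100}Z_J(\vp),\qquad\vp\in\bT^2,\quad|z|\le R/4 .
\end{equation}
We use induction on $|J|$. If $|J|\le Laq^2$, the slope bound follows from regularity. Otherwise, remove the last $Laq^2$ steps from $J$ to obtain $J'$. By \eqref{e.long} for $J'$, the function $Z_{J'}$ satisfies \eqref{e.rough}, so Lemma~\ref{l.slope} bounds the slope of $Z_J$. Now cut $J$ into intervals of length $aq^2$ and a final shorter piece. Proposition~\ref{p.analytic} with $G_0=1$, followed by \eqref{e.complex} for the last piece, gives \eqref{e.long}. This proves the claim. The same holds for the reversals.

To deduce (H1), we shift the contour in $\vp_2$. By \eqref{e.long},
\[
|A_J(k,k')|\le e^{R/100}e^{-\pi R|\delta||k_2-k_2'|/2}\max Z_J,
\]
and $R|\delta|\ge c/q$. Also $A_J=HBH$ for a positive operator $B$ with $\int B1=\lambda_J$. Every entry of $B$ is thus at most $\lambda_J$ in modulus, so
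\[
|A_J(k,k')|\le e^{-c|(k-k')\cdot\omega|^2}\max Z_J .
\]
Since $|k|\le C(|k_2|+|k\cdot\omega|)$, the geometric mean of the two bounds gives $\|A_J\|_r\le Cqe^{R/100}\max Z_J$.

It remains to bound the oscillation. Let $J=[s,t]$. Iterating \eqref{e.long} with $z\in[-1,1]$ shows that $\log Z_{s,t-1}$ is within $Ca^2q$ of a function of $\vp_1$ alone. The operator $H$ maps any positive function of $\vp_1$ to one whose logarithm has oscillation at most $C$. Hence $\osc\log Z_J\le Ca^2q$, and likewise for $Z_J^*$. We conclude that on $\Omega_q$,
\begin{equation}\label{e.Xpoly}
X_r(J)\le Ca^2q\le\ell\qquad\text{for all }J\subset[0,3T].
\end{equation}

\subsection{Ellipticity}
Decreasing the absolute constant $\kappa_*$ at the outset if necessary, we may assume that the bound $C\kappa_*$ in Lemma~\ref{l.shift}(ii) is at most $\frac12$. Let $t_0=Mq^2$, with $M$ from Proposition~\ref{p.width}(i) for $\kappa=\kappa_*$ and $w=1/\kappa_*$. Take $s=0$ and $\sigma,t$ as in (H2), and write $g=g_\sigma$ and $J=[\sigma,\sigma+t_0]$. Let $\kappa=\min(1,c_2/5)$.

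With probability at least $\frac13-o(1)\ge\frac14$, the following three events occur:
\begin{itemize}
\item $\Omega_q$;
\item the reversal of $J$ has $\inf w^{\kappa_*}\ge1/\kappa_*$;
\item $Z_{s,\sigma}$ and $Z^*_{\sigma,t}$ have slope at most $\kappa$.
\end{itemize}
For the third event, we use \eqref{e.regular} if the interval in question is shorter than $L(\kappa)aq^2$, and otherwise Lemma~\ref{l.slope} together with \eqref{e.long}. Only two intervals are involved, so no union bound over $[0,3T]$ is needed. We now show that on these events $\sigma$ is $\ell$-elliptic.

First we bound $g$. We have $|\hat g|\le1$, and \eqref{e.Xpoly} gives $\|g\|_r\le e^{Ca^2q}$. Hence $\max g\le(aq)^C$. By \eqref{e.long} for $Z$ and $Z^*$, we also have
\[
|\hat g(k)|\le e^{R/50-\pi R|\delta||k_2|/2}.
\]
With $Q=1/|\delta|$, consider the average
\[
\frac1Q\int\Big(1-\frac{|y|}Q\Big)_+g(\vp+\omega y)\,dy=\sum_k\hat g(k)\me_k(\vp)\Big(\frac{\sin\pi Qk\cdot\omega}{\pi Qk\cdot\omega}\Big)^2 .
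\]
The term $k=0$ equals $1$. The numbers $k\cdot\omega$ with $|k_2|<q'/2$ are $|\delta|$-separated, so the other terms in this range contribute at most $\sum_{j\ne0}(\pi j)^{-2}=\frac13$. For $|k_2|\ge q'/2$ we have $|\delta k_2|\ge\frac14$, and these terms contribute at most $Cqe^{-R/3}=o(1)$. Thus the average is at least $\frac12$. Since $g$ has slope at most $2\kappa$ and $Q\le(a+1)q$, it follows that
\begin{equation}\label{e.window}
\int_0^qg(\vp+\omega y)\,dy\ge e^{-3\kappa a},\qquad\vp\in\bT^2 .
\end{equation}

Given $v$ and $v'$, let $\Delta(\vp)$ be the conditional expectation of $|v(\vp_\sigma)-v'(\vp_{\sigma+t_0})|^2$ given $\vp_\sigma=\vp$. The bracket in \eqref{e.elliptic} is then $\int g\Delta$. On a leaf, given the position $y$ at time $\sigma$, the position at time $\sigma+t_0$ has density proportional to $K_J(\cdot,y)Z^*_{\sigma+t_0,t}$. Lemma~\ref{l.shift}(ii), for the reversal of $J$, shows that the densities for $y$ and $y'$ have common mass at least $\frac12$ when $|y-y'|\le2q$. Integrating over this common part gives
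\[
|v(y)-v(y')|^2\le4\big(\Delta(y)+\Delta(y')\big),\qquad|y-y'|\le2q .
\]

Let $y\ge0$; the other case is symmetric. Join $0$ to $y$ through the minimum points of $\Delta$ on the intervals $[jq,(j+1)q]$, $0\le j\le y/q$. By \eqref{e.window} and the Cauchy--Schwarz inequality,
\[
|v(0)-v(y)|^2\le C(1+y)\Big(\Delta(0)+\Delta(y)+e^{3\kappa a}\int_0^{y+q}g\Delta\Big).
\]
Multiply by $g(0)g(y)$ and integrate over the base point $\vp$ of the leaf. This gives \eqref{e.elliptic} with the constant $(aq)^Ce^{3\kappa a}\le\ell$.

We have proved $\mathbf H(\ell,r,\frac14)$ for arbitrarily large $\ell$. Theorem~\ref{t.main} now follows from Theorem~\ref{t.criterion}. \qed

\subsection{Weak forcing}
Take $r=t_0=1$ and $\beta\le1$. When all kicks vanish, the left side of \eqref{e.elliptic} equals
\[
\sum_k|\hat v(k)|^2\,|1-e^{2\pi iyk\cdot\omega}|^2 .
\]
The bracket on the right is at least $\sum_k|\hat v(k)|^2(1-e^{-4\pi^2\nu(k\cdot\omega)^2})$. So \eqref{e.elliptic} holds with a constant $C_\nu\ge1$ in place of $\ell$.

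Fix $\ell\ge\max(\ell_*,e^6C_\nu)$. For small $\beta$, we have $\sum_{j\in[0,3T]}\|F_j\|_1\le1$ with probability at least $1-T^{-8P}$. On this event $X_1\le2$ by \eqref{e.crude}, and every polymer measure has a density in $[e^{-2},e^2]$ with respect to the free one. Hence $\mathbf H(\ell,1,\frac14)$ holds, and Theorem~\ref{t.weak} follows. \qed

\section{Generic frequencies}\label{s.generic}

\begin{proof}[Proof of Theorem~\ref{t.generic}]
First let $\alpha$ be rational, so that the leaves are circles. Since $\cK$ spans $\R^2$, the function $F^*=\sum_{k\in\cK}\cos2\pi k\cdot\vp$ attains its maximum on a finite set. Choose a leaf $\mathcal L_1$ that meets this set and a leaf $\mathcal L_2$ that does not, and pick $\vp^i\in\mathcal L_i$. Define
\[
\Delta(F)=\log\int_{\mathcal L_1}e^F-\log\int_{\mathcal L_2}e^F,\qquad Y_t=\log Z_{0,t}(\vp^1)-\log Z_{0,t}(\vp^2).
\]
We have $\Delta(0)=0$ and $\Delta(\lambda F^*)\to\infty$ as $\lambda\to\infty$. So for every $C_2$, the events $\{\Delta(F_j)<1\}$ and $\{\Delta(F_j)>C_2\}$ have positive probability.

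On a closed leaf, the kernel of $H$ is bounded above and below. The kernel of $A_j$ on $\mathcal L_i$ is therefore within a deterministic factor of the constant $\int_{\mathcal L_i}e^{F_j}$. If $C_2$ is large, replacing one kick from the first event by a kick from the second increases $Y_t$ by at least $1$, whatever the other kicks are.

We can sample each kick so that, with a fixed positive probability, a fair coin chooses between the laws conditioned on these two events. Condition on everything except the outcomes of the $m$ coins used in $[0,t]$. Every chain in the subset $\{|Y_t|\le L\}$ of $\{0,1\}^m$ has at most $2L+1$ elements. By Erd\H os's extension of Sperner's theorem \cite{Erd45}, such a subset has at most $(2L+1)\binom m{\lfloor m/2\rfloor}$ elements. Since $m\to\infty$ in probability as $t\to\infty$, we obtain $\PP[\osc\log Z_{0,t}>L]\to1$ for every $L$.

For fixed kicks and fixed $t$, $\osc\log Z_{0,t}$ is continuous in $\alpha$. Hence, for each integer $L$, the set of $\alpha$ such that $\PP[\osc\log Z_{0,t}>L]>\frac12$ for some $t$ is open. It contains the rationals. The intersection of these sets over $L$ is the required residual set. Finally, property (ii) in the definition of flatness would imply tightness.
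\end{proof}

\appendix
\section{Gaussian estimates}\label{s.gauss}

The proof of Lemma~\ref{l.force} rests on the following inequality for the derivative of a convex function along a rotation.

\begin{lemma}\label{l.rotation}
Let $\xi$ be a standard Gaussian vector and $\mathsf J$ an antisymmetric matrix. Let $G$ be smooth and convex, with $|\mathsf J\nabla G|\le L$. Then
\[
\EE\exp\big(\lambda\,\mathsf J\xi\cdot\nabla G(\xi)\big)\le e^{\lambda^2L^2/2},\qquad\lambda\in\R .
\]
\end{lemma}

\begin{proof}
Let $\Theta(\xi)=\xi+\lambda\mathsf J\nabla G(\xi)$. If $\Theta(\xi)=\Theta(\xi')$, then antisymmetry gives $(\xi-\xi')\cdot(\nabla G(\xi)-\nabla G(\xi'))=0$. The Hessian $\mathsf H$ of $G$ is positive semidefinite, so it annihilates $\xi-\xi'$ along the segment between the two points. The two gradients are thus equal, and so $\xi=\xi'$. Hence $\Theta$ is injective.

Its Jacobian is $\det(\mathrm{Id}+\lambda\mathsf H^{1/2}\mathsf J\mathsf H^{1/2})$. This is at least $1$, because $\mathsf H^{1/2}\mathsf J\mathsf H^{1/2}$ is antisymmetric. Changing variables in the Gaussian measure of the image of $\Theta$, we get
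\[
1\ge\EE\,e^{(|\xi|^2-|\Theta(\xi)|^2)/2}=\EE\exp\Big(\lambda\,\mathsf J\xi\cdot\nabla G-\frac{\lambda^2}2|\mathsf J\nabla G|^2\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.force}]
Let $I=[0,t]$, and let $\xi$ collect the Gaussian coefficients of its kicks. Let $G(\xi)$ be either $\log K_I^\vp(x,y)$ or $\log\int K_I^\vp(0,y)e^{\theta y}dy$. In both cases $G$ is the logarithm of a positive mixture of exponentials of linear forms, each of norm at most $C\sqrt t$. So $G$ is smooth and convex, and $|\nabla G|\le C\sqrt t$.

Translating $\vp_2$ by $\psi$ rotates each pair $(\xi_{j,k},\xi'_{j,k})$ through the angle $2\pi k_2\psi$. Thus $\partial_{\vp_2}G=\mathsf J\xi\cdot\nabla G$ for an antisymmetric $\mathsf J$ of norm at most $C$. Lemma~\ref{l.rotation} gives
\begin{equation}\label{e.subgauss}
\PP\big[|\partial_{\vp_2}G|>\lambda\sqrt t\,\big]\le2e^{-c\lambda^2},
\end{equation}
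which proves (i).

For (ii), let $B^0$ be a bridge from $0$ to $0$ on $[0,t]$, and define on $\bT^2\times\bT^2$
\[
V(\vp',\vt)=\log\E\exp\sum_{j=1}^tF_j\big(\vp'+j\vt+\omega B^0_{j-\frac12}\big).
\]
By \eqref{e.kernel}, $\log K_I^\vp(x,y)=\log p_t(x-y)+V(\vp',\vt)$, where $\vt=\omega(x-y)/t$ and $\vp'=\vp+\omega y-\omega(x-y)/(2t)$. Hence $W_I\le\max_{\bT^4}|\partial_{\vp'_2}V|$. The argument above gives \eqref{e.subgauss} for $\partial_{\vp_2'}V$ at each point of $\bT^4$.

Outside an event of probability $Cte^{-c\lambda^2}$, all kicks have $\|F_j\|_1\le\lambda$. Then $\partial_{\vp_2'}V$ is Lipschitz with constant $Ct^3\lambda^2$. Its maximum modulus is thus within $\frac12$ of the maximum over a deterministic net of $Ct^{12}\lambda^8$ points. A union bound over the net completes the proof.
\end{proof}

\end{document}
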